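# Numerical homogenization without logarithms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be any bounded, symmetric, uniformly elliptic coefficient on a Lipschitz domain in $\mathbb R^d$. We construct a finite element space for $-\operatorname{div}A\nabla u=f$ whose basis functions are supported on the vertex patches of a mesh of size $H$. Its stiffness matrix has $O(H^{-d})$ nonzero entries and its energy error is $O(H)\|f\|_{L^2}$. Previous constructions lose a power of $\log(1/H)$. After precomputation, this accuracy is reached in $O(H^{-d})$ operations per load vector. We also determine how many basis functions the worst vertex needs: a bounded number if $d=2$, and the order $\log\log(1/H)$ if $d\ge3$.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded Lipschitz domain. Let $A$ be measurable and symmetric with $I\le A\le\Lambda I$. Let $V=H^1_0(\Omega)$ (Dirichlet case) or $V=H^1(\Omega)$ (Neumann case). For $f\in L^2(\Omega)$, let $u=Gf\in V$ solve
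$$a(u,v):=\int_\Omega A\nabla u\cdot\nabla v=(f,v)\qquad\text{for all }v\in V.$$
In the Neumann case $f$ and $u$ have mean zero. Unlabelled norms of functions are $L^2(\Omega)$ norms.

For the Laplacian on a convex domain, linear finite elements give the error $CH\|f\|$ with supports of diameter $O(H)$ and a matrix with $O(H^{-d})$ nonzero entries. By Weyl's law, no space of dimension $O(H^{-d})$ achieves a better order. The basic question of numerical homogenization is whether the same is possible for every $A$, with a basis adapted to $A$ but independent of $f$.

### Previous results

The answer is yes for special classes, such as unidirectional coefficients [6]. For general $A$, the known constructions have a logarithmic overhead.

* **Larger supports.** The localized orthogonal decomposition [17] uses supports of diameter $H|\log H|$. The super-localized method [14] aims at $H|\log H|^{(d-1)/d}$ and assumes that its basis is stable.
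* **More functions per vertex.** Grasedyck, Greff and Sauter [12] need $O(|\log H|^{d+1})$ functions per vertex. They observed that $O(1)$ suffice in examples. The spectral method of Babuška and Lipton [7] and its mixed version by Alber, Ma and Scheichl [2] have essentially the same exponent. Ma [16] lowered it to $d$.
* **The best bound.** Hauck, Ma and Peterseim [13] prove that the local $n$-widths of $A$-harmonic functions decay like $\exp(-cn^{1/(d-1)})$, and credit a first proof to Jin. This lowers the count to $|\log H|^{d-1}$. It also gives the local decay rate conjectured in [14] on interior Cartesian patches. The exponent is sharp even for the Laplacian, so better estimates of these widths cannot remove the logarithm.
* **Fast solvers.** The complexity bounds for rough coefficients in [8, 9, 20] also contain logarithmic factors.

Ye [22] proved that no method converges uniformly in $A$ if it uses a bounded number of functions per element, each supported in and *computed from* a bounded number of element layers. He states as unresolved the *support-only problem*, in which the basis may depend on all of $A$.

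### New results

Let $\mathcal N\subset\overline\Omega$ be a set of nodes with mutual distances at least $H/\kappa$. Let $(\chi_z)_{z\in\mathcal N}$ be a Lipschitz partition of unity on $\Omega$ with
$$0\le\chi_z\le1,\qquad |\nabla\chi_z|\le\kappa/H,\qquad \chi_z=0\text{ outside }B(z,H).$$
The hat functions of a quasi-uniform mesh are an example. Throughout, $H$ is sufficiently small. Constants depend only on $\Omega,\Lambda,\kappa$ and fixed parameters such as $s,\gamma,p$. They do not depend on $A$, $H$ or $f$.

**Theorem 1.** *Fix an integer $s\ge0$ and $\gamma\in[0,1)$. There are spaces $X_z\subset V$ of dimension $n_z$, consisting of functions supported in $\operatorname{supp}\chi_z$ and depending only on $A|_{B(z,H^\gamma)}$, such that the Galerkin solution $u_H\in X_H=\sum_zX_z$ satisfies*
$$\|\nabla(u-u_H)\|\le CH^{1+s}\|f\|_{H^s(\Omega)}.$$
*Moreover:*

*(a) $\sum_z e^{cn_z}\le CH^{-d}$. In particular, both $\dim X_H$ and the number of nonzero entries of the stiffness matrix are at most $CH^{-d}$.*

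*(b) $\max_z n_z\le C\log\log(1/H)$.*

*(c) If $d=2$, then $\max_zn_z\le C$.*

The bound (b) is sharp in every dimension $d\ge3$.

**Theorem 2.** *Let $d\ge3$, $\Omega=(-1,1)^d$ and $V=H_0^1(\Omega)$. There are a scalar uniformly elliptic coefficient, a constant $c>0$ and scales $H_k$ with $\log(1/H_k)\asymp2^k$, such that the following holds for large $k$. Let $X\subset V$ be a subspace whose restriction to every ball of radius $H_k$ has dimension at most $n$, where $2n+2\le k$. Then*
$$\sup_{\|f\|=1}\ \inf_{v\in X}\|\nabla(Gf-v)\|\ge c\,H_k^{\,1-4^{-n}/32}.$$

So a bounded number of functions per element, with supports of diameter $O(H)$, loses a power of $H$. An error $O(H_k)$ forces a local dimension $n\ge\log_4\log(1/H_k)-C$. The support-only problem therefore has a positive answer for $d=2$, and a negative answer for $d\ge3$ once the contrast exceeds a fixed constant. By Theorem 1(a), the obstruction does not affect the total cost.

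**Theorem 3.** *Consider the Dirichlet case with $s=\gamma=0$. There are a spanning set $(\varphi_i)$ of $X_H$, with each $\varphi_i$ in some $X_z$, and a linear algorithm with the following properties. It stores $O(H^{-d})$ numbers, independent of $f$. In $O(H^{-d})$ arithmetic operations it maps the load vector $((f,\varphi_i))_i$ to the coefficients of a function $\tilde u_H\in X_H$ with $\|\nabla(u-\tilde u_H)\|\le CH\|f\|$.*

For the mixed problem of [2] we obtain a method with the sparsity of the Raviart–Thomas element. It needs no augmentation term and no local solves depending on $f$.

**Corollary 4.** *Let $d\in\{2,3\}$ and let $\Omega$ carry a quasi-uniform simplicial mesh of size $H$. Let $\Pi^0$ be the $L^2$ projection onto piecewise constants. There is an $H(\operatorname{div})$-conforming space $\Sigma_H$, spanned by fields supported on vertex patches, that forms a uniformly inf-sup stable pair with the piecewise constants (of mean zero in the Neumann case). The mixed system has $O(H^{-d})$ nonzero entries, and its solution $(\mathbf q_H,\bar u_H)$ satisfies*
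$$\operatorname{div}\mathbf q_H=-\Pi^0f,\qquad \|A\nabla u-\mathbf q_H\|+\|u-\bar u_H\|\le CH\|f\|.$$

### Method and scope

A source at distance $\rho$ from a patch only has to be resolved there to relative accuracy $(H/\rho)^p$, for a fixed $p$. For each single $\rho$ this takes $O(1)$ functions. The difficulty is to serve all $\log(1/H)$ scales with the same functions.

We show that *every* coefficient is close to a constant matrix, in the sense of homogenization, at all but $O(1)$ scales around a typical point. One space of fixed dimension serves an entire run of such scales, however long.

Several ideas are borrowed.

* The subadditive matrices of Section 3 come from stochastic homogenization (Dal Maso–Modica, Armstrong–Smart; see [3]).
* Counting bad scales with a monotone quantity is the principle of quantitative differentiation [10].
* The iteration by compactness follows Avellaneda and Lin [5].
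* Lemma 5 is a form of the determinant argument of Li and Wang used in [13].

Our constants come partly from compactness and are not explicit in $\Lambda$. Local problems are assumed to be solved exactly. We do not estimate the cost of the precomputation or the condition number of the Galerkin matrix. Theorem 3 does not invert that matrix.

## 2. Local spaces that work at all scales

Extend $A$ by $I$ outside $\Omega$. Fix $x\in\overline\Omega$ and write $B_\rho=B(x,\rho)$. Let $\|\cdot\|_\rho$ and $\operatorname{dist}_\rho$ denote the norm and distance in $L^2(\Omega\cap B_\rho)$. Let $V(B_\rho)$ consist of the $v\in V$ that vanish outside $B_\rho$.

For such $v$, the embedding $W^{1,2d/(d+2)}(\Omega)\subset L^2(\Omega)$ and Hölder's inequality give $\|v\|\le C\rho\|v\|_{H^1}$. Hence there is $R_0\le1$ such that $\|v\|\le C\rho\|\nabla v\|$ whenever $\rho\le R_0$. We also take $R_0$ so small that every $B(x,R_0)$ lies in $\Omega$ or in a Lipschitz boundary chart. Radii of local problems are always at most $R_0$.

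Define $G_\rho g\in V(B_\rho)$ by $a(G_\rho g,v)=(g,v)$ for all $v\in V(B_\rho)$. Then
$$\|G_\rho g\|_\rho\le C\rho^2\|g\|_\rho.\tag{1}$$

We say that $w\in L^2(\Omega\cap B_\rho)$ solves $\mathcal Lw=g$ in $B_\rho$ if

* $\zeta w\in V$ for all $\zeta\in C_c^\infty(B_\rho)$, and
* $a(w,v)=(g,v)$ for all $v\in V(B_{\rho'})$ and $\rho'<\rho$.

Testing with $\zeta^2w$ gives Caccioppoli's inequality
$$\|\nabla w\|_{t\rho}\le C_t\big(\rho^{-1}\|w\|_\rho+\rho\|g\|_\rho\big),\qquad 0<t<1.\tag{2}$$
The solutions with $g=0$ therefore form a closed subspace $\mathcal H_\rho$ of $L^2(\Omega\cap B_\rho)$.

We write $\sigma_1\ge\sigma_2\ge\dots$ for singular values. Recall that $\sigma_{n+1}$ is the least error with which an $n$-dimensional space approximates the image of the unit ball.

**Lemma 5.** *For $0<t<1$ and $j\ge1$, the restriction $\mathcal H_\rho\to\mathcal H_{t^j\rho}$ satisfies $\sigma_n\le(C_tn^{-1/d})^j$.*

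*Proof.* Let $j=1$ and $h\in\mathcal H_\rho$. By (2), a cutoff $\zeta$ equal to $1$ on $B_{t\rho}$ gives $\|\zeta h\|_{H^1(\Omega)}\le C_t\rho^{-1}\|h\|_\rho$. Extend $\zeta h$ to $H^1(\mathbb R^d)$. Replace it by its averages on $\ell^d$ congruent subcubes of the cube circumscribed about $B_\rho$. The error is at most $C_t\ell^{-1}\|h\|_\rho$, so $\sigma_n\le C_tn^{-1/d}$.

In general the restriction is a product of $j$ such operators. The quantity $\sigma_1\cdots\sigma_n$ is the norm of the $n$-th exterior power, so it is submultiplicative. Thus $\sigma_n^n\le(C_t^n(n!)^{-1/d})^j$. Now use $n!\ge(n/e)^n$. ∎

Let $2r\le R\le R_0$. We say that $S\subset L^2(\Omega\cap B_r)$ has **order $p$ up to $R$** if
$$\operatorname{dist}_r(h,S)\le C\,(r/\rho)^p\,\|h\|_\rho\qquad\text{for all }\rho\in[r,R]\text{ and }h\in\mathcal H_\rho,\tag{3}$$
with $C=C(\Omega,\Lambda,p)$. For bounded $\rho/r$ this inequality is trivial. Let $\Omega^+$ be the $1$-neighbourhood of $\Omega$.

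**Proposition 6.** *For each integer $p\ge1$ there is a function $b\ge0$ with $\int_{\Omega^+}e^{cb}\le C$ such that the following holds. For all $x,r,R$ there is a space $S$ of order $p$ up to $R$ with*

*(a) $\dim S\le C(1+\inf_{B_r}b)$;*

*(b) $\dim S\le C\log\log(8R/r)$;*

*(c) $\dim S\le C$ if $d=2$.*

It suffices to construct one space for each bound and take the smallest. Parts (a) and (c) are proved in Sections 3 and 4.

*Proof of (b).* Put $\rho_i=2^{2^i}r$ for $i\ge0$. Choose $n$ with $C_{1/2}\,n^{-1/d}\le2^{-2p}$. If $\rho_i\le R$, Lemma 5 gives a space $S_i$ of dimension less than $n$ with
$$\operatorname{dist}_r(h,S_i)\le 2^{-2p2^i}\|h\|_{\rho_i}=(r/\rho_{i+1})^p\|h\|_{\rho_i}\qquad(h\in\mathcal H_{\rho_i}).$$
This implies (3) for $\rho_i\le\rho\le\rho_{i+1}$. Take $S=\sum_iS_i$. ∎

## 3. Every coefficient homogenizes at most scales

### Good cubes

Cubes are axis-parallel. For a cube $Q$, define a symmetric matrix $\mathbf a(Q)$ by
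$$\xi\cdot\mathbf a(Q)\xi=\min\Big\{\frac1{|Q|}\int_QA\nabla v\cdot\nabla v\ :\ v-\xi\cdot y\in H^1_0(Q)\Big\}.$$
Then $I\le\mathbf a(Q)\le\Lambda I$, and $\mathbf a(Q)\xi$ is the average of $A\nabla v$ for the minimizer $v$. Gluing minimizers shows that $\mathbf a(Q)\le\operatorname{avg}_P\mathbf a(P)$, where $P$ runs over the $2^d$ dyadic children of $Q$.

Call $Q$ **$k$-good** if $|\mathbf a(P)-\mathbf a(Q)|\le1/k$ for all dyadic descendants $P$ of generation at most $k$. Here $|\cdot|$ is the Frobenius norm. Otherwise call $Q$ $k$-bad.

**Lemma 7.** *Let $\nu(y)$ count the $k$-bad dyadic subcubes of a cube $Q_0$ that contain $y$. With $M=2^{kd}k^5d\Lambda^2$,*
$$\int_{Q_0}e^{\nu/(2M)}\le2|Q_0|.$$

*Proof.* The trace of a product of two positive semidefinite matrices is nonnegative. So, averaging over the children of any cube $Q$,
$$\begin{aligned}\operatorname{avg}|\mathbf a(P)-\mathbf a(Q)|^2&=\operatorname{avg}|\mathbf a(P)|^2-|\mathbf a(Q)|^2-2\operatorname{tr}\big[\mathbf a(Q)(\operatorname{avg}\mathbf a(P)-\mathbf a(Q))\big]\\&\le\operatorname{avg}|\mathbf a(P)|^2-|\mathbf a(Q)|^2.\end{aligned}$$
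Let $P^*$ be the parent of $P$. Telescoping over generations gives
$$\sum_{P\subsetneq Q}|P|\,|\mathbf a(P)-\mathbf a(P^*)|^2\le d\Lambda^2|Q|.$$
Each bad cube has a descendant $P$ of generation between $1$ and $k$ with $|\mathbf a(P)-\mathbf a(P^*)|>k^{-2}$. Each $P$ arises in this way from at most $k$ cubes, each of volume at most $2^{kd}|P|$. Hence the bad subcubes of any cube $Q$ have total volume at most $M|Q|$.

Pointwise, $\nu^m\le m!\sum\mathbf 1_{Q_m}$, summed over chains $Q_1\supseteq\dots\supseteq Q_m$ of bad subcubes. Therefore $\int_{Q_0}\nu^m\le m!\,M^m|Q_0|$. Sum the exponential series. ∎

We use the following standard facts about G-convergence [15].

* Every sequence of symmetric fields with $I\le A_k\le\Lambda I$ on a bounded open set has a subsequence that G-converges to a field $A_\infty$ of the same class.
* G-convergence is local, and solutions of Dirichlet problems converge weakly in $H^1$.
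* If $A_k$-harmonic functions $v_k$ converge weakly to $v$ in $H^1$ of an open subset, then $A_k\nabla v_k\rightharpoonup A_\infty\nabla v$ there.

**Lemma 8.** *Let $Q_k\supset B(0,1)$ be cubes of side at most $12$, with $Q_k$ being $k$-good for a coefficient $A_k$. Then a subsequence of $(A_k)$ G-converges on $B(0,1)$ to a constant matrix.*

*Proof.* Pass to a subsequence along which $Q_k\to Q$, $\mathbf a_k(Q_k)\to\bar A$, and $A_k$ G-converges to $A_\infty$ on a large ball.

Let $P$ be a dyadic subcube of $Q$ and $P_k$ the corresponding subcube of $Q_k$. The minimizers on $P_k$, extended by $\xi\cdot y$, are bounded in $H^1$. Any weak limit equals $\xi\cdot y$ outside $P$ and is $A_\infty$-harmonic inside $P$. So it is the minimizer for $A_\infty$. The fluxes are bounded in $L^2$ and converge weakly on compact subsets of the interior of $P$. Hence
$$\mathbf a_\infty(P)=\lim\mathbf a_k(P_k)=\bar A.$$

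Glue the $A_\infty$-minimizers on all subcubes of one generation. The result has the minimal energy on $Q$, so it is the minimizer $v$ on $Q$. Thus $v-\xi\cdot y\in H^1_0(P)$ for every dyadic $P$. Poincaré's inequality on arbitrarily small cubes forces $v=\xi\cdot y$. So $A_\infty$ has average $\bar A$ on every $P$, and $A_\infty=\bar A$ a.e. in $Q$. ∎

### One good scale

Call $B_\rho$ **$k$-good** if it lies in $\Omega$ and in some $k$-good cube of side at most $12\rho$.

Let $\Pi_\rho$ be the $L^2(B_\rho)$ projection onto polynomials of degree at most $p$. Let $N$ be the dimension of the space of harmonic polynomials of degree at most $p$. This dimension is the same for every constant coefficient. Given $\eta>0$, call $W\subset\mathcal H_\rho$ **regular on $B_\rho$** if
$$\dim W=N\qquad\text{and}\qquad\|w-\Pi_\rho w\|_\rho\le\eta\|\Pi_\rho w\|_\rho\quad\text{for all }w\in W.$$
This definition does not mention a homogenized matrix, so that matrix may drift from scale to scale.

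**Lemma 9.** *There are $\eta,\theta\in(0,\frac12]$ and $k$, depending only on $d,\Lambda,p$, such that for every $k$-good ball $B_\rho$:*

*(i) a regular space on $B_\rho$ exists;*

*(ii) every regular space $W$ on $B_\rho$ restricts to a regular space on $B_{\theta\rho}$;*

*(iii) for every such $W$ and every $h\in\mathcal H_\rho$, we have $\operatorname{dist}_{\theta\rho}(h,W)\le\theta^p\|h\|_\rho$.*

*Proof.* Rescale so that $B_\rho=B(0,1)$.

*Step 1: constant coefficients.* Let $A=\bar A$ be constant and $h\in\mathcal H_1$. The Taylor polynomial $Th$ of degree $p$ at $0$ is $\bar A$-harmonic. There is $C_1=C_1(d,\Lambda,p)\ge1$ such that, for $\theta\le\frac12$ and polynomials $P$ of degree at most $p$,
$$\|Th-\Pi_1h\|_1\le C_1\|h-\Pi_1h\|_1,\qquad \|h-Th\|_\theta\le C_1\theta^{p+1+d/2}\|h\|_1,$$
$$\theta^{p+d/2}\|P\|_1\le C_1\|P\|_\theta.$$
The first inequality is the interior derivative estimate for $h-\Pi_1h$, which is annihilated by $(\operatorname{div}\bar A\nabla)^{p+1}$. The second follows from Taylor's theorem and interior estimates, and the third from scaling. Fix
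$$\eta=\frac1{2C_1},\qquad\theta=\frac{\eta}{16C_1^2}.$$

Let $W$ be regular and $w\in W$. Then $\|Tw\|_1\ge\frac12\|\Pi_1w\|_1\ge\frac14\|w\|_1$. By counting dimensions, $T$ maps $W$ onto the $\bar A$-harmonic polynomials of degree at most $p$. Also
$$\|w-Tw\|_\theta\le4C_1^2\theta\|Tw\|_\theta=\tfrac\eta4\|Tw\|_\theta.$$
Hence $\|\Pi_\theta w\|_\theta\ge\frac12\|Tw\|_\theta$. So restriction to $B_\theta$ is injective on $W$, and
$$\|w-\Pi_\theta w\|_\theta\le\tfrac\eta2\|\Pi_\theta w\|_\theta.\tag{4}$$

Given $h\in\mathcal H_1$, choose $w\in W$ with $Tw=Th$. Then $\|w\|_1\le4\|Th\|_1\le8C_1\|h\|_1$, so
$$\|h-w\|_\theta\le9C_1^2\theta^{p+1}\|h\|_1\le\tfrac12\theta^p\|h\|_1.\tag{5}$$

*Step 2: compactness.* Suppose that for each $k$ there is a counterexample $A_k$. By Lemma 8 we may assume that $A_k$ G-converges on $B_1$ to a constant $\bar A$. By (2), any $L^2(B_1)$-bounded sequence of $A_k$-harmonic functions has a subsequence converging to an $\bar A$-harmonic function, weakly in $L^2(B_1)$ and strongly in $L^2(B_\theta)$.

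Take a basis of the $\bar A$-harmonic polynomials of degree at most $p$. The $A_k$-harmonic functions with the same boundary values converge to this basis in $L^2(B_1)$. Their span is regular for large $k$, so (i) holds for large $k$.

Suppose that regular spaces $W_k$ violate (ii) or (iii) along a subsequence. Choose bases $(w_{k,i})_i$ of $W_k$ with $(\Pi_1w_{k,i})_i$ orthonormal, and pass to limits $w_i$ as above. The $\Pi_1w_i$ are orthonormal. By weak lower semicontinuity, $W=\operatorname{span}(w_i)$ is regular for $\bar A$.

The bases converge strongly on $B_\theta$, so (4) gives (ii) for large $k$. If $h_k$ with $\|h_k\|_1=1$ violate (iii), then their limit contradicts (5). ∎

### Proof of Proposition 6(a)

Fix $\eta,\theta,k$ from Lemma 9. Let $\rho_j=\theta^{-j}r$, and let $J$ be maximal with $\rho_J\le R$. For $j=J,\dots,1$ we choose $E_j\subset\mathcal H_{\rho_j}$ such that
$$\operatorname{dist}_{\rho_{j-1}}(h,E_j)\le\theta^p\|h\|_{\rho_j}\qquad(h\in\mathcal H_{\rho_j}).\tag{6}$$

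* If $B_{\rho_j}$ is not good, Lemma 5 provides $E_j$ of bounded dimension.
* If $j<J$ and both $B_{\rho_j}$ and $B_{\rho_{j+1}}$ are good, let $E_j$ be the restriction of $E_{j+1}$.
* For any other good $B_{\rho_j}$, let $E_j$ be any regular space.

By Lemma 9(ii) and induction, $E_j$ is regular whenever $B_{\rho_j}$ is good. So (6) holds for all $j$.

Put $S=\sum_jE_j|_{B_r}$. Given $h\in\mathcal H_{\rho_j}$, subtract successively elements of $E_j,\dots,E_1$. This gives $\operatorname{dist}_r(h,S)\le\theta^{jp}\|h\|_{\rho_j}$, and (3) follows. The second case adds nothing to $S$, so
$$\dim S\le C\big(1+\#\{j:B_{\rho_j}\text{ is not good}\}\big).$$

By the one-third trick, there are $3^d$ dyadic lattices such that each ball of radius $\rho$ lies in a lattice cube of side at most $12\rho$. Define
$$b(y)=\#\{k\text{-bad lattice cubes of side}\le16\text{ containing }y\}+\log^+\frac1{\operatorname{dist}(y,\partial\Omega)}.$$
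Lemma 7, Hölder's inequality and the Lipschitz property of $\partial\Omega$ give $\int_{\Omega^+}e^{cb}\le C$.

Let $y\in B_r$, and suppose that $B_{\rho_j}$ is not good. Then either $\operatorname{dist}(y,\partial\Omega)\le2\rho_j\le2$, or $y$ lies in a bad lattice cube of side between $2\rho_j$ and $12\rho_j$. There are at most $C(1+b(y))$ such $j$. ∎

## 4. The plane: proof of Proposition 6(c)

**Reduction.** If $B_{R_0}\not\subset\Omega$, flatten the boundary by a $\lambda$-bi-Lipschitz map $\Phi$ of the plane. Then reflect, oddly in the Dirichlet case and evenly in the Neumann case. Each $h\in\mathcal H_\rho$ becomes a solution on the full disc $B(\Phi(x),\rho/\lambda)$, with norm at most $C\|h\|_\rho$. The new coefficient is uniformly elliptic and does not depend on $h$ or $\rho$.

It therefore suffices to treat full discs $D_\rho=B(0,\rho)$ with $\rho\ge8r$. We may assume that $A=I$ outside a bounded set.

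Call a complex function $F\in H^1_{\rm loc}$ *$A$-analytic* if $\nabla\operatorname{Im}F$ is $A\nabla\operatorname{Re}F$ rotated by $\pi/2$. These functions form a real vector space. The Jacobian of $F$ is $A\nabla\operatorname{Re}F\cdot\nabla\operatorname{Re}F$, so $F$ is $K$-quasiregular, with $K$ depending only on the ellipticity constants.

We use two classical theorems [1, 4].

* **Stoilow.** A nonconstant $K$-quasiregular map on $D_\rho$ equals $g\circ\varphi$, where $g$ is holomorphic and $\varphi:D_\rho\to D_1$ is a $K$-quasiconformal homeomorphism with $\varphi(0)=0$. In particular, the maximum principle and the argument principle hold.
* **Mori.** Such a $\varphi$ satisfies $|\varphi(y)|\le16(|y|/\rho)^{1/K}$.

**Generalized polynomials.** These are analogues of Bers' formal powers. Fix an integer $n\ge Kp$. Let $P$ be a complex polynomial of degree less than $n$. Since $(A-I)\nabla\operatorname{Re}P$ has compact support, Lax–Milgram gives $\psi$ with $\nabla\psi\in L^2(\mathbb R^2)$ such that $\operatorname{Re}P+\psi$ is $A$-harmonic in the plane. Complete it to an $A$-analytic function $w_P$.

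Near infinity, $w_P-P$ is holomorphic with square integrable derivative. We may therefore fix the additive constants so that $w_P-P\to0$. The space $W=\{w_P\}$ has real dimension $2n$. By the argument principle, each nonconstant $w\in W$ takes every value at most $n-1$ times, counted with multiplicity. We show that $S=\operatorname{Re}W$ has order $p$.

**Interpolation.** Rescale so that $\rho=2$ and $r\le\frac14$. Let $h$ be $A$-harmonic in $D_2$. Complete it to an $A$-analytic $F$ whose imaginary part has mean zero on $D_{3/2}$. The imaginary part is harmonic for $A/\det A$. So (2), Poincaré's inequality and the De Giorgi–Moser bound give $\sup_{D_1}|F|\le C\|h\|_{L^2(D_2)}$. Normalize $h$ so that the right-hand side is $1$.

Choose $n$ distinct points in $D_r$. Evaluation at these points is injective on $W$, hence onto $\mathbb C^n$. So some $w\in W$ agrees with $F$ there. We may assume $w\not\equiv F$.

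We claim that $|w|\le C$ on $D_{1/2}$. This is clear if $w$ is constant. Otherwise put $\phi=\log\log\max(|w|,e)$. The area formula gives
$$\int|\nabla\phi|^2\le Kn\int_{|\zeta|>e}\frac{d^2\zeta}{|\zeta|^2\log^2|\zeta|}=2\pi Kn.$$
Hence $\phi$ has oscillation at most $C$ on some circle $\partial D_t$ with $\frac12<t<1$.

If $|w|>1$ on this whole circle, then $w$ and $w-F$ have the same winding number there. Then $w$ has at least $n$ zeros, which is impossible. So $\phi$ vanishes somewhere on the circle, and $|w|\le C$ on it. The maximum principle proves the claim.

Now factor $F-w=g\circ\varphi$ on $D_{1/2}$. By Mori's theorem, $|\varphi|\le\varepsilon:=16(2r)^{1/K}$ on $D_r$. The function $g$ is bounded by $C$ and has $n$ zeros of modulus at most $\varepsilon$. Dividing by their Blaschke product gives
$$|F-w|\le C(2\varepsilon)^n\le Cr^p\qquad\text{on }D_r.$$
This implies (3). ∎

## 5. Proof of Theorem 1

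**The space.** Fix an integer $p\ge d+(2s+4)/(1-\gamma)$. Put $r=2H$, $r_j=2^jr$ and $R=R_0H^\gamma$. Let $J$ be maximal with $r_J\le R$. With balls centred at $z$, define the compact operator
$$\mathcal M_z:\bigoplus_{j=1}^J\mathcal H_{r_j}\to\mathcal H_r,\qquad (h_j)_j\mapsto\sum_{j=1}^J2^{jp}\,h_j|_{B_r}.$$
Let $S_z$ be the span of its left singular vectors with singular value greater than $1$. Then
$$\operatorname{dist}_r\Big(\sum_jh_j,\,S_z\Big)^2\le\sum_j2^{-2jp}\|h_j\|_{r_j}^2\qquad(h_j\in\mathcal H_{r_j}).\tag{7}$$
Let $\mathbb P_{s-1}$ denote the polynomials of degree less than $s$, with $\mathbb P_{-1}=\{0\}$. Define
$$X_z=\chi_z\,\big(S_z+G_{r_J}\mathbb P_{s-1}\big).$$
This space depends only on $A|_{B(z,H^\gamma)}$. Its construction does not need to identify the good scales.

**Dimension.** Let $S$ be the space of order $p+1$ from Proposition 6. Let $(h_j)$ lie in the unit ball of the domain of $\mathcal M_z$.

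The tail $\sum_{j>j_0}2^{jp}h_j$ lies within $C2^{-j_0}\le\frac12$ of $S$, for a fixed $j_0$. The remaining sum is bounded in $\mathcal H_{2r}$. By Lemma 5 it lies within $\frac12$ of a fixed space of bounded dimension. Hence $\dim S_z\le\dim S+C$.

This proves (b) and (c). It also gives
$$e^{c'\dim S_z}\le CH^{-d}\int_{B(z,2H)}e^{cb}.$$
Summing over $z$ proves the exponential bound in (a). Choose a basis of $X_H$ from the union of bases of the $X_z$. The number of nonzero matrix entries is then at most
$$\sum_{|z-z'|\le2H}n_zn_{z'}\le C\sum_zn_z^2\le CH^{-d}.$$

**Error.** Extend $f$ to $H^s(\mathbb R^d)$. Let $P_z$ be its $L^2(B_r)$ projection onto $\mathbb P_{s-1}$, and put $g_z=f-P_z$. If $P'$ is the corresponding projection on $B_{r_j}$, then
$$\|P'-P_z\|_{L^2(B_{r_j})}\le C2^{j(s+d/2)}\|f-P'\|_{L^2(B_r)}.$$
The Bramble–Hilbert lemma therefore gives
$$\|g_z\|_{r_j}\le C2^{j(2s+d/2)}H^s\|f\|_{H^s(B_{r_j})}.\tag{8}$$

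On $B_{r_1}$ we have the telescoping identity
$$u-G_{r_J}P_z=G_{r_1}g_z+\sum_{j=1}^Jh_j,\tag{9}$$
where $h_j=G_{r_{j+1}}g_z-G_{r_j}g_z$ for $j<J$ and $h_J=u-G_{r_J}f$. Each $h_j$ lies in $\mathcal H_{r_j}$. By (1) and (7) there is $v_z\in G_{r_J}P_z+S_z$ with
$$\|u-v_z\|_r^2\le C\sum_{j=1}^J2^{-2jp}r_j^4\|g_z\|_{r_j}^2+C2^{-2Jp}\big(\|u\|_{r_J}^2+\|f\|_{r_J}^2\big).\tag{10}$$

We have $\mathcal L(u-v_z)=g_z$ in $B_r$. So (2), the product rule and bounded overlap give
$$\Big\|\nabla\Big(u-\sum_z\chi_zv_z\Big)\Big\|^2+\sum_z\|\nabla(u-v_z)\|_H^2\le C\sum_z\big(H^{-2}\|u-v_z\|_{2H}^2+H^2\|g_z\|_{2H}^2\big).\tag{11}$$
The balls $B(z,r_j)$ overlap at most $C2^{jd}$ times. By (8) and (10), the right-hand side of (11) is at most
$$C\Big(H^{2+2s}\sum_{j\ge1}2^{j(4+4s+2d-2p)}+H^{-2}2^{J(d-2p)}\Big)\|f\|_{H^s(\Omega)}^2.$$
Since $2^{-J}\le CH^{1-\gamma}$, our choice of $p$ bounds this by $CH^{2+2s}\|f\|^2_{H^s(\Omega)}$. Céa's lemma finishes the proof. ∎

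## 6. The fast solver and the mixed method

In this section $s=\gamma=0$, so $p\ge d+4$.

### Proof of Theorem 3

We use an $\mathcal H^2$-matrix [9] whose ranks grow with the level, as in [21]. The new ingredient is that Proposition 6 bounds the ranks on the finest levels.

Let $Y=\bigoplus_zL^2(\Omega\cap B(z,2H))$, and let $\mathcal E:L^2(\Omega)\to Y$ be the restriction map, so that $\|\mathcal E\|\le C$. Put $\mathbb G=\mathcal EG\mathcal E^*$ and $\mathbf f=(\chi_zf)_z$. Then $\mathbb G$ is self-adjoint and $\mathbb G\mathbf f=\mathcal Eu$.

**The tree.** Put $\varrho_l=(\sqrt d+2)2^lH$, and let $\bar l$ be maximal with $2\varrho_{\bar l}\le R_0$. Level $l\in\{0,\dots,\bar l\}$ consists of the half-open dyadic cubes $Q$ of side $2^lH$ that contain a node. Choose a node $x_Q$ in each. Then $B(z,2H)\subset B(x_Q,\varrho_l)$ for all nodes $z\in Q$.

For $l\ge1$ and balls centred at $x_Q$, there is a space $S_Q$ with
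$$\operatorname{dist}_{\varrho_l}(h,S_Q)\le C(H/\rho)^p\|h\|_\rho\qquad(2\varrho_l\le\rho\le R_0,\ h\in\mathcal H_\rho)\tag{12}$$
and $\dim S_Q\le C\big(2^{l/2}+\inf_{B_{\varrho_l}}b\big)$.

Indeed, a space of order $2p$ handles $\rho\ge4^lH$. For smaller $\rho$, use Lemma 5 with $j=4pd$ and $t=2^{-1/j}$. The restriction $\mathcal H_{2\varrho_l}\to\mathcal H_{\varrho_l}$ then has $\sigma_n\le Cn^{-4p}$, so $\lceil2^{l/2}\rceil$ further functions give the accuracy $C4^{-lp}$. By (7), the spaces $S_z$ also satisfy (12), with $2H$ in place of $\varrho_l$.

**Nested spaces.** Let $Y_Q\subset Y$ consist of the components with $z\in Q$. On level $0$ put $U_Q=\bigoplus_{z\in Q}S_z$. On higher levels, restrict $S_Q$ into $Y_Q$, and let $U_Q$ be its orthogonal projection onto the sum of the children's spaces. Let $I_Q$ and $P_Q$ be the orthogonal projections onto $Y_Q$ and $U_Q$. Since $\int_{\Omega^+}b^2\le C$ and $d\ge2$,
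$$\sum_Q(1+\dim U_Q)^2\le C\sum_l2^l(2^lH)^{-d}\le CH^{-d}.\tag{13}$$

**The operator.** Call two cubes of level $l$ *far* if their distance is at least $3\varrho_l$. Let $\mathcal P$ consist of

* the far pairs that lie on level $\bar l$ or whose parents are not far, and
* the pairs on level $0$ that are not far.

This symmetric family partitions $\mathcal N\times\mathcal N$, and each cube occurs in boundedly many pairs. Define
$$\widetilde{\mathbb G}=\sum_{(Q,Q')\in\mathcal P}P_Q\mathbb GP_{Q'}.$$

Use orthonormal bases $(v_{z,i})$ of the $S_z$ and orthonormal bases of the $U_Q$. The level-$0$ coordinates of $\mathbf f$ are the loads $(f,\chi_zv_{z,i})$. To evaluate $\widetilde{\mathbb G}\mathbf f$, pass coordinates from children to parents, apply one small matrix for each pair in $\mathcal P$, and pass the results back down. By (13), storage and work are $O(H^{-d})$.

**Accuracy.** We claim that for a pair in $\mathcal P$ on level $l$,
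$$\|(I_Q-P_Q)\mathbb GI_{Q'}\|\le C2^{-l}H^2.\tag{14}$$
Take a unit vector $\mathbf g\in Y_{Q'}$, and put $g=\mathcal E^*\mathbf g$ and $w=Gg$. For $l=0$, the claim follows from (10) applied to $w$.

For $l\ge1$, the function $g$ vanishes on $B(x,2\varrho_l)$ for every node $x\in Q$. Telescope as in (9), around $x$, with the radii $2^j\varrho_l\le R_0$. This gives $w=\sum_{j\ge1}h_j$ on $B(x,2\varrho_l)$, where $h_j\in\mathcal H_{2^j\varrho_l}$ has norm at most $C(2^j\varrho_l)^2$.

By (12), $w$ is therefore within $C2^{l(2-p)}H^2$ of $S_z$ for every node $z\in Q$. The same holds for $S_{\hat Q}$, for every cube $\hat Q\subseteq Q$ of positive level.

Put $e_{\hat Q}=\|(I_{\hat Q}-P_{\hat Q})\mathcal Ew\|$. Nestedness and Pythagoras' theorem give
$$e_{\hat Q}^2\le\sum_{Q''\text{ child of }\hat Q}e_{Q''}^2+C\operatorname{dist}(w,S_{\hat Q})^2.$$
There are at most $C2^{ld}$ nodes and cubes inside $Q$. So $e_Q\le C2^{l(2+d/2-p)}H^2$, which proves (14).

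By symmetry, $\|I_Q\mathbb GI_{Q'}-P_Q\mathbb GP_{Q'}\|\le C2^{-l}H^2$. Each level has boundedly many blocks in every block row and column. Summing over levels gives $\|\mathbb G-\widetilde{\mathbb G}\|\le CH^2$.

Thus $(v_z)=\widetilde{\mathbb G}\mathbf f\in\bigoplus_zS_z$ satisfies $\sum_z\|u-v_z\|_{2H}^2\le CH^4\|f\|^2$. Inequality (11), with $g_z=f$, gives the error bound for $\tilde u_H=\sum_z\chi_zv_z$. ∎

### Proof of Corollary 4

Let $\chi_z$ be the hat functions. Let $\Sigma=H(\operatorname{div})$ in the Dirichlet case and $\Sigma=H_0(\operatorname{div})$ in the Neumann case. For $v\in S_z$, the field $\chi_zA\nabla v$ lies in $\Sigma$ and has divergence $\nabla\chi_z\cdot A\nabla v$.

For $\mathbf t\in\Sigma$ and each element $K$, solve $\Delta\phi_K=(1-\Pi^0)\operatorname{div}\mathbf t$ on $K$ with zero Neumann data. Put $\mathcal C\mathbf t=\mathbf t-\nabla\phi_K$ on $K$. Then
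$$\mathcal C\mathbf t\in\Sigma,\qquad\operatorname{div}\mathcal C\mathbf t=\Pi^0\operatorname{div}\mathbf t,\qquad\|\mathbf t-\mathcal C\mathbf t\|\le H\|\operatorname{div}\mathbf t\|.$$

Let $RT_0\subset\Sigma$ be the lowest-order Raviart–Thomas space, and set
$$\Sigma_H=RT_0+\sum_z\mathcal C(\chi_zA\nabla S_z).$$
The sparsity follows from the bound on $\dim S_z$. Inf-sup stability is inherited from $RT_0$. All divergences are piecewise constant, so the mixed problem is well posed and $\operatorname{div}\mathbf q_H=-\Pi^0f$.

Put $\mathbf q=A\nabla u$ and $\mathbf t=\sum_z\chi_zA\nabla v_z$, with $v_z$ from (10). Then $\operatorname{div}\mathbf t=\sum_z\nabla\chi_z\cdot A\nabla(v_z-u)$. By (11), the field $\mathbf e=\mathbf q-\mathcal C\mathbf t$ satisfies
$$\|\mathbf e\|+H\|\operatorname{div}\mathbf e\|\le CH\|f\|.$$
The commuting projection of [11] gives $\mathbf r\in RT_0$ with $\operatorname{div}\mathbf r=\Pi^0\operatorname{div}\mathbf e$ and $\|\mathbf r\|\le C(\|\mathbf e\|+H\|\operatorname{div}\mathbf e\|)$. So $\mathcal C\mathbf t+\mathbf r\in\Sigma_H$ has divergence $-\Pi^0f$ and lies within $CH\|f\|$ of $\mathbf q$.

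The error $\mathbf q-\mathbf q_H$ is $A^{-1}$-orthogonal to the divergence-free fields in $\Sigma_H$. Hence $\|\mathbf q-\mathbf q_H\|\le CH\|f\|$. Finally, inf-sup stability gives $\|\Pi^0u-\bar u_H\|\le C\|\mathbf q-\mathbf q_H\|$, and $\|u-\Pi^0u\|\le CH\|f\|$. ∎

## 7. Proof of Theorem 2

We first take $d=3$. We build a coefficient for which a different angular mode decays most slowly in each of many ranges of scales. Exchanging modes across scales is familiar from counterexamples to unique continuation [19]. Here it is done by twisting one hemisphere against the other.

### Step 1: scales

Divide $[0,\infty)$ into consecutive blocks $k=1,2,\dots$. Block $k$ consists of $k$ intervals, of lengths $2^k,2^{k-1},\dots,2$. Its right endpoint $T_k$ satisfies $2^k\le T_k\le2^{k+2}$. Put $h_0=1$, $h_k=e^{-T_k}$ and $H_k=2h_k$.

Number all the intervals as $[t_m,t_{m+1}]$, $m\ge0$, with lengths $L_m$. Let $\tau$ be piecewise linear with $\tau(t_m)=m$. Then $0\le\tau'\le1$.

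### Step 2: the coefficient

Choose a bi-Lipschitz map $\psi$ from $[0,\pi]\times[0,\pi/2]$ onto the quarter sphere $\{\omega\in\mathbb S^2:\omega_2\ge0,\ \omega_3\le0\}$ such that $\psi(\xi,\pi/2)=(\cos\xi,\sin\xi,0)$. It exists because both sets are bi-Lipschitz discs, and bi-Lipschitz maps of the circle extend radially.

The other three sides of the rectangle are mapped into the plane $\omega_2=0$. Define $\psi(-\xi,\beta)$ as the mirror image of $\psi(\xi,\beta)$ in that plane. Then $\psi$ maps $(\mathbb R/2\pi\mathbb Z)\times[0,\pi/2]$ onto the southern hemisphere. It identifies only the pairs $(\pm\xi,0)$.

Let $O_\tau$ be reflection in the equatorial plane, followed by rotation through $\pi\tau$ about the polar axis. For $t>0$, $\alpha\in\mathbb R/2\pi\mathbb Z$, $\beta\in[0,\pi]$ and $\tau=\tau(t)$, define
$$\Theta(t,\alpha,\beta)=\begin{cases}e^{-t}\,\psi(\alpha+\tau\beta,\ \beta),&\beta\le\pi/2,\\ e^{-t}\,O_\tau\,\psi(\alpha+\tau(\beta-\pi),\ \pi-\beta),&\beta\ge\pi/2.\end{cases}$$
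The two formulas agree at $\beta=\pi/2$. The map $\Theta$ covers the punctured unit ball and is locally piecewise bi-Lipschitz. It identifies only the pairs $(t,\pm\alpha,\beta)$ with $\beta\in\{0,\pi\}$.

Consider the vector fields
$$Z_0=\partial_t,\qquad Z_1=\partial_\alpha,\qquad Z_2=\partial_\beta-\tau\partial_\alpha.$$
They form a frame of determinant one. Let $M=e^t(Z_0\Theta,Z_1\Theta,Z_2\Theta)$. Up to an orthogonal matrix, the columns of $M$ are
$$-\psi+(\text{a tangent vector of size }O(|\tau'|)),\qquad \partial_1\psi,\qquad \pm\partial_2\psi.$$
So $M$ and $M^{-1}$ are uniformly bounded, although $\tau$ is unbounded.

With $\delta=1/224$, define
$$A\circ\Theta=|\det M|^{-1}M\operatorname{diag}(1,\delta,\delta)M^{\mathsf T}$$
in the unit ball, and $A=I$ outside. This field is uniformly elliptic. Writing $\hat u=u\circ\Theta$ and $\hat v=v\circ\Theta$, a change of variables gives
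$$\int_{B(0,1)}A\nabla u\cdot\nabla v=\int e^{-t}\big(Z_0\hat u\,Z_0\hat v+\delta Z_1\hat u\,Z_1\hat v+\delta Z_2\hat u\,Z_2\hat v\big)\,dt\,d\alpha\,d\beta.\tag{15}$$

### Step 3: separated solutions

Let $e_m=\cos(\alpha+m\beta)$. These functions are mutually orthogonal in $L^2(d\alpha\,d\beta)$. They are even in $\alpha$ at $\beta=0,\pi$, so they define locally Lipschitz functions on the punctured ball.

Let $v$ be smooth. At $\beta=0,\pi$, the function $\hat v$ is even in $\alpha$ and $Z_2e_m$ is odd. Integration by parts therefore produces no boundary terms:
$$\delta\int(Z_1e_m\,Z_1\hat v+Z_2e_m\,Z_2\hat v)\,d\alpha\,d\beta=q_m(t)\int e_m\hat v\,d\alpha\,d\beta,\tag{16}$$
where $q_m(t)=\delta\big(1+(m-\tau(t))^2\big)$.

Let $g_m$ minimize $\int_{t_m}^\infty e^{-t}(g'^2+q_mg^2)\,dt$ subject to $g(t_m)=1$. Truncation shows that $0\le g_m\le1$. Variations that are constant for large $t$ are admissible, and they give
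$$-g_m'(t)=\int_t^\infty e^{t-t'}q_m(t')g_m(t')\,dt'.$$
So $g_m$ decreases and $g_m''-g_m'=q_mg_m$. Put $\mu=|m-\tau(t)|$. Since $|\tau'|\le1$,
$$-g_m'(t)\le\delta(\mu^2+2\mu+3)\,g_m(t)\le4q_m(t)\,g_m(t).$$

Let interval $m$ belong to block $k$. The lengths halve within a block, so
$$\int_{t_m}^{T_k+1}q_m\,dt\le\delta L_m\sum_{l\ge0}2^{-l}\big(1+(l+1)^2\big)=14\,\delta L_m.$$
Hence $g_m\ge e^{-L_m/4}$ on $[t_m,T_k+1]$.

Fix a smooth $\zeta$ with $\zeta=0$ on $(-\infty,0]$ and $\zeta=1$ on $[1,\infty)$. Define $u_m$ by
$$\hat u_m=\zeta(t-t_m)\,g_m(t)\,e_m.$$
This function is bounded, has finite energy and is supported in $\{|x|\le e^{-t_m}\}$. So $u_m\in H^1_0(\Omega)$. We have $e^{-t}g_m'(t)\to0$, so (15) and (16) give $u_m=Gf_m$ with
$$\hat f_m=e^{2t}|\det M|^{-1}\big((\zeta'-\zeta'')g_m-2\zeta'g_m'\big)e_m.$$
The bracket is uniformly bounded and supported in $[t_m,t_m+1]$. Thus
$$\|f_m\|\le Ce^{t_m/2}\le Ce^{(T_k-L_m)/2}.$$

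On the annulus $D_k=\{h_k/e<|x|<h_k\}$ we have $\|u_m\|_{L^2(D_k)}\ge ce^{-3T_k/2-L_m/4}$. After normalizing so that $\|f_m\|=1$, we obtain
$$\|u_m\|_{L^2(D_k)}\ge c\,h_k^2\,e^{L_m/4}.$$

### Step 4: counting modes

Let $\mathcal I$ index the first $2n+2$ intervals of block $k$. For $m\in\mathcal I$,
$$L_m/4\ge2^{k-2n-3}\ge4^{-n}T_k/32.$$
The $u_m$ are orthogonal on $D_k$ for the measure $e^{-3t}dt\,d\alpha\,d\beta$, which is uniformly comparable to Lebesgue measure. In a Hilbert space, the squared distances of $2n+2$ orthonormal vectors from a space of dimension at most $n+1$ sum to at least $n+1$. So every space $Y$ with $\dim Y\le n+1$ satisfies
$$\Big(\operatorname{avg}_{m\in\mathcal I}\operatorname{dist}_{L^2(D_k)}(u_m,Y)^2\Big)^{1/2}\ge c\,h_k^{\,2-4^{-n}/32}.\tag{17}$$

### Step 5: a scalar coefficient

By the theorem of Marino and Spagnolo [18], $A$ is a G-limit of scalar coefficients with uniform positive upper and lower bounds.

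Put $A^{(0)}=A$. Obtain $A^{(k)}$ from $A^{(k-1)}$ by inserting one of these scalar coefficients on the shell $\{h_k<|x|<h_{k-1}\}$. By locality of G-convergence, we can choose it so that the solution operators satisfy
$$\|G^{(k)}f_m-G^{(k-1)}f_m\|\le h_k^3$$
for the finitely many $m$ in blocks $1,\dots,k$. The fields $A^{(k)}$ converge a.e. to a scalar uniformly elliptic $\tilde A$, and so $G^{(k)}f\to\tilde Gf$ for each $f$.

For $m$ in block $k$, the function $u_m$ is supported in $\{|x|\le h_{k-1}\}$, where $A^{(k-1)}=A$. Thus $G^{(k-1)}f_m=u_m$. It follows that $\tilde u_m=\tilde Gf_m$ satisfies $\|\tilde u_m-u_m\|\le2h_k^3$. So (17) also holds for the $\tilde u_m$ when $k$ is large.

Let $X'\subset H^1(B(0,h_k))$ have dimension at most $n$. Apply (17) to $Y=X'+\mathbb R$ and use Poincaré's inequality:
$$\operatorname{avg}_{m\in\mathcal I}\ \inf_{v\in X'}\|\nabla(\tilde u_m-v)\|^2_{L^2(B(0,h_k))}\ge c\,h_k^{\,2(1-4^{-n}/32)}.\tag{18}$$
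This proves the theorem for $d=3$.

### Step 6: higher dimensions

Write $x=(x',x'')\in\mathbb R^3\times\mathbb R^{d-3}$ and use the scalar coefficient $\tilde A(x')$. Fix $\varphi\in C_c^\infty((-1,1)^{d-3})$ equal to $1$ on $[-\frac12,\frac12]^{d-3}$. The functions $w_m=\tilde u_m(x')\varphi(x'')$ have right-hand sides $f_m\varphi-\tilde A\tilde u_m\Delta\varphi$, which are bounded in $L^2$.

Tile $[-\frac12,\frac12]^{d-3}$ by cubes $K$ of diameter at most $h_k$. Each set $B(0,h_k)\times K$ lies in a ball of radius $H_k$. So averaging over $x''\in K$ maps $X$ to a space of dimension at most $n$ on $B(0,h_k)$.

Apply (18) to that space, use Jensen's inequality, and sum over $K$. This gives
$$\operatorname{avg}_{m\in\mathcal I}\ \inf_{v\in X}\|\nabla(w_m-v)\|^2\ge c\,h_k^{\,2(1-4^{-n}/32)},$$
and the theorem follows. ∎
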